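\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\actson}{\curvearrowright}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sel}{\operatorname{sel}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fM}{\mathfrak{M}}
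\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\begin{center}
{\LARGE\bf Inner amenability and closedness of inner automorphism groups:
a solution of Schmidt's problem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that an ICC group is inner amenable if and only if it has a free ergodic probability measure preserving action whose orbit equivalence relation has a non-closed group of inner automorphisms. We also construct a finitely generated inner amenable group, a central extension of an ICC group by $\Z/2\Z$, that has no such action. These two results settle a problem posed by Schmidt in 1987. The same method shows that all $\ell^2$-Betti numbers of an inner amenable group vanish.
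\end{abstract}

\section*{Introduction}

A free ergodic probability measure preserving (pmp) action $\Gamma \actson (X,\mu)$ of a countably infinite group gives rise to an equivalence relation $\cR$ and to a II$_1$ factor $M = L^\infty(X,\mu) \rtimes \Gamma$. The symmetry groups $\Out \cR$ and $\Out M$ are Polish precisely when the corresponding groups of inner automorphisms are closed. In \cite{PV08}, Popa and Vaes computed both groups for families of generalized Bernoulli actions and proved closedness for these families. They also raised the problem of which Polish groups arise as $\Out M$; see \cite{Va24} for recent progress. The present paper deals with the question that comes before any such computation: for which groups $\Gamma$ is $\Out \cR$ a Polish group, whatever the action? We compare three properties of $\Gamma$.
\begin{enumerate}
\item {\it The Schmidt property:} for some free ergodic action, $\Inn \cR$ is not closed in $\Aut \cR$.
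\item {\it Central sequences in a crossed product:} for some free ergodic action, $M$ has a central sequence that does not lie asymptotically in $L^\infty(X,\mu)$.
\item {\it Inner amenability:} $\Gamma$ carries a conjugation invariant mean that vanishes on finite sets.
\end{enumerate}
Each property implies the next one, see \cite{Ch,JS}.

\subsubsection*{Schmidt's problem}

Effros \cite{Ef} introduced inner amenability and showed that it follows from property Gamma of the group factor $\cL(\Gamma)$. Vaes \cite{Va12} showed that the converse fails. Schmidt \cite[Problem 4.6]{Sc} asked whether the converse holds for equivalence relations: does every inner amenable group have the first property in the list? The question reappears as Problem 9.3 in Kechris's book \cite{Ke}. Positive answers were found by Kida \cite{Ki} for Baumslag--Solitar groups and for the groups of \cite{Va12}, by Tucker-Drob \cite{TD} for linear groups, and by Kida and Tucker-Drob \cite{KT2} for groups with infinite FC-center. The latter two authors developed a general framework for the problem in \cite{KT1}. As far as we know, it remained open both in general and for groups with infinite conjugacy classes (ICC).

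We show that the answer is positive for all ICC groups. For these groups, the three properties above are therefore equivalent. We also show that the answer is negative in general. Our counterexample is a central extension of an ICC group by $\Z/2\Z$. In view of \cite{KT2}, a nontrivial finite FC-center is the only possible source of counterexamples.

\subsubsection*{$\ell^2$-Betti numbers}

Cheeger and Gromov \cite{CG} proved that all $\ell^2$-Betti numbers of a group with an infinite amenable normal subgroup vanish. For inner amenable groups, vanishing in degree one is due to Chifan, Sinclair and Udrea \cite{CSU}, and Tucker-Drob \cite{TD} strengthened this to fixed price one. We prove vanishing in all degrees, which to our knowledge was open from degree two onwards.

It follows that crossed products by groups with a nonzero $\ell^2$-Betti number are never McDuff. This is in line with the conjecture of Popa and Vaes \cite{PV14} that such crossed products have a unique Cartan subalgebra. We do not prove that conjecture, and we do not determine which Polish groups are of the form $\Out M$.

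\subsubsection*{Methods}

Our basic tool is the coupling of all probability measures on a countable set by one family of exponential clocks. It is well known in probability and computer science \cite{Br,KlT,AS}. It turns an almost conjugation invariant measure into an almost equivariant random group element. This alone gives the result on $\ell^2$-Betti numbers. For Schmidt's problem, we observe that the random element moves at least half of the space bijectively. We then rebuild the action so that this partial transformation becomes almost trivial. Building extensions of an action in order to accommodate a given central sequence is an idea that appears in \cite{Ki,TD,KT2}.

The counterexample uses the Kazhdan groups with alternating quotients of Caprace and Kassabov \cite{CK}. We obtain finitely supported elements of an infinite product as commutators, in the manner of B.H.~Neumann \cite{Ne}. We get a spectral gap in a semidirect product from a single orbit of vectors, in the manner of Alon, Lubotzky and Wigderson \cite{ALW}.

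\subsubsection*{Organization of the paper}

Section \ref{sec.statement} contains the terminology and the main theorems. Section \ref{sec.clocks} introduces the clocks. In Section \ref{sec.criterion}, we reduce the Schmidt property to a local condition, which we verify for inner amenable ICC groups in Section \ref{sec.icc}. Section \ref{sec.betti} treats $\ell^2$-Betti numbers. The counterexample is constructed in Section \ref{sec.example}.

\section{Statement of the main results}\label{sec.statement}

Let $\Gamma \actson (X,\mu)$ be free and ergodic, with orbit equivalence relation $\cR$. The group $\Inn \cR$ is the full group of $\cR$. It consists of the measure preserving automorphisms of the form $x \mapsto \gamma(x)x$, where $\gamma : X \to \Gamma$ is measurable. The group $\Aut \cR$ is its normalizer in $\Aut(X,\mu)$.

\begin{definition}
A sequence $T_n \in \Inn \cR$ is \emph{central} if
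$$\mu(T_n B \mathbin{\triangle} B) \to 0 \quad\text{and}\quad \mu(\{x \mid T_n g x \neq g T_n x\}) \to 0$$
for all measurable $B \subset X$ and all $g \in \Gamma$. It is \emph{nontrivial} if $\liminf_n \mu(\{x \mid T_n x \neq x\}) > 0$. The group $\Gamma$ has the \emph{Schmidt property} if one of its free ergodic pmp actions admits a nontrivial central sequence.
\end{definition}

Central sequences are the sequences in $\Inn \cR$ that converge to the identity in the Polish group $\Aut \cR$. By the open mapping theorem, $\Inn \cR$ is closed if and only if there is no nontrivial central sequence, see \cite{Ke}. The \emph{FC-center} of $\Gamma$ is the subgroup of elements with a finite conjugacy class. So $\Gamma$ is ICC when its FC-center is trivial.

\subsection{Schmidt's problem}

\begin{theorem}\label{thm.icc}
Let $\Gamma$ be ICC or virtually torsion free. The following are equivalent.
\begin{enumerate}
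\item $\Gamma$ has the Schmidt property.
\item For some free ergodic action, $L^\infty(X,\mu) \rtimes \Gamma$ has a bounded central sequence $(x_n)$ with $\|x_n - E_{L^\infty(X,\mu)}(x_n)\|_2 \not\to 0$.
\item $\Gamma$ is inner amenable.
\end{enumerate}
In particular, $\Out \cR$ is Polish for all free ergodic actions of $\Gamma$ if and only if $\Gamma$ is not inner amenable.
\end{theorem}

The implications $1 \Rightarrow 2 \Rightarrow 3$ are classical and hold for every group. For the first, take the unitaries implementing $T_n$. For the second, the squared $2$-norms of the Fourier coefficients of $x_n - E_{L^\infty(X,\mu)}(x_n)$ are almost conjugation invariant, and they tend to zero pointwise by freeness. The new implication is $3 \Rightarrow 1$.

Kida and Tucker-Drob \cite{KT2} proved that every group with infinite FC-center has the Schmidt property. We therefore get the following.

\begin{corollary}
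An inner amenable group without the Schmidt property has a finite and nontrivial FC-center.
\end{corollary}

This last case does occur.

\begin{theorem}\label{thm.example}
There exists a finitely generated inner amenable group $\Gamma$, with FC-center of order $2$, such that $\Inn \cR$ is closed in $\Aut \cR$ for every free ergodic pmp action of $\Gamma$.
\end{theorem}

The quotient of this group by its center is ICC and inner amenable, so it has the Schmidt property. Hence the Schmidt property does not pass to central extensions by $\Z/2\Z$.

\subsection{Vanishing of $\ell^2$-Betti numbers}

\begin{theorem}\label{thm.betti}
If $\Gamma$ is inner amenable, then $\beta_n^{(2)}(\Gamma) = 0$ for all $n \geq 0$.
\end{theorem}

For instance, an inner amenable group with a finite classifying space has Euler characteristic zero. The implications $1 \Rightarrow 2 \Rightarrow 3$ above also give the following.

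\begin{corollary}
Suppose that $\beta_n^{(2)}(\Gamma) > 0$ for some $n$, and let $\Gamma \actson (X,\mu)$ be free and ergodic. Then $\Out \cR$ is Polish. The factor $L^\infty(X,\mu) \rtimes \Gamma$ is not McDuff, and it is full if and only if the action is strongly ergodic.
\end{corollary}

\subsection{Conventions}

The group $\Gamma$ is always countably infinite and $\Gamma$-sets are countable. Actions on standard probability spaces preserve the measure, which is always denoted by $\mu$. Unless stated otherwise, $\Gamma$ acts on itself and on its subsets by conjugation. The letter $S$ stands for a finite subset of $\Gamma$. If $I$ is a $\Gamma$-set, the generalized Bernoulli action on $X_0^I$ is given by $(gx)_i = x_{g^{-1}i}$.

\section{Invariant means and exponential clocks}\label{sec.clocks}

Let $\Omega$ be a $\Gamma$-set. A finitely supported probability measure $\lambda$ on $\Omega$ is called \emph{$(S,\eps)$-invariant} if $\|s\lambda - \lambda\|_1 < \eps$ for all $s \in S$. We use the following standard facts.
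\begin{itemize}
\item Let $m$ be an invariant mean and let $\Omega_0 \subset \Omega$ satisfy $m(\Omega_0) = 1$. By Day's convexity argument, $m$ is a weak$^*$ limit of $(S,\eps)$-invariant measures supported in $\Omega_0$. If $m$ is atomless, averaging measures with disjoint supports gives $(S,\eps)$-invariant measures with arbitrarily small atoms.
\item An invariant mean can be conditioned on an invariant subset of positive mass. It can also be pushed forward along an equivariant map that assigns to every point a nonempty finite subset of another $\Gamma$-set, by choosing a uniformly random element of that subset.
\item If $\Gamma$ is ICC, every invariant mean on $\Gamma - \{e\}$ is atomless.
\end{itemize}

The \emph{clock space} of $\Omega$ is the generalized Bernoulli action on $(0,\infty)^\Omega$, whose base carries the exponential law. For a finitely supported probability measure $\lambda$ on $\Omega$, let $\sel_\lambda(x)$ be the almost surely unique $\om \in \supp \lambda$ that minimizes $x_\om / \lambda(\om)$.

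\begin{lemma}\label{lem.clocks}
The map $\sel_\lambda$ has law $\lambda$ and satisfies $\sel_\lambda(gx) = g \cdot \sel_{g^{-1}\lambda}(x)$. For two such measures $\lambda,\rho$ and all $\om \in \Omega$,
$$\mu(\sel_\lambda = \sel_\rho = \om) \geq \frac{\min(\lambda(\om),\rho(\om))}{1 + \frac12 \|\lambda-\rho\|_1} \; .$$
In particular, $\mu(\sel_\lambda \neq \sel_\rho) \leq \|\lambda - \rho\|_1$.
\end{lemma}
\begin{proof}
The first two statements are immediate. Write $p = \min(\lambda,\rho)$ and $q = \max(\lambda,\rho)$, and assume that $p(\om) > 0$. Both maps select $\om$ as soon as $x_\om / p(\om) < x_{\om'}/q(\om')$ for all $\om' \neq \om$. This event has probability $p(\om) / (p(\om) + \sum_{\om' \neq \om} q(\om'))$. Since $\sum q = 1 + \frac12\|\lambda-\rho\|_1$, the inequality follows. Summing over $\om$ and using $\sum p = 1 - \frac12\|\lambda-\rho\|_1$ gives the last statement.
\end{proof}

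\begin{definition}
A \emph{move} for an action $\Gamma \actson (X,\mu)$ is a pair $(\gamma,D)$, where $\gamma : X \to \Gamma$ is measurable with finite range, $D \subset X$ is measurable, and, writing $Tx = \gamma(x)x$,
$$\gamma(x) \neq e \quad\text{and}\quad \gamma(Tx) = \gamma(x) \quad\text{for all}\;\; x \in D \; .$$
The move is \emph{$(S,\eps)$-central} if, for all $s \in S$,
$$\mu(\{x \mid \gamma(sx) \neq s\gamma(x)s^{-1}\}) < \eps \quad\text{and}\quad \mu(sD \mathbin{\triangle} D) < \eps \; .$$
\end{definition}

For $x \in D$, we have $x = \gamma(Tx)^{-1}Tx$. So $T$ is a measure preserving bijection of $D$ onto $T(D)$. If the move is $(S,\eps)$-central and $s \in S$, then $sx \in D$ and $T(sx) = sTx$ for all $x \in D$ outside a set of measure $2\eps$. Hence $\mu(sT(D) \mathbin{\triangle} T(D)) \leq 4\eps$.

\begin{lemma}\label{lem.move}
Let $\lambda$ be an $(S,\eps)$-invariant measure on $\Gamma$. On the clock space of $\Gamma$, put $\gamma = \sel_\lambda$ and $D = \{x \mid \gamma(x) \neq e, \; \gamma(Tx) = \gamma(x)\}$. Then $(\gamma,D)$ is an $(S,4\eps)$-central move and
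$$\mu(D \cap \{\gamma = t\}) \geq \lambda(t)/2 \quad\text{for all}\;\; t \neq e \; .$$
\end{lemma}
\begin{proof}
Fix $s \in S$ and call $x$ good if $\gamma(sx) = s\gamma(x)s^{-1}$. By Lemma \ref{lem.clocks}, the points that are not good have measure less than $\eps$. If $x \in D$ and both $x$ and $Tx$ are good, then $sx \in D$. Since $T$ preserves the measure on $D$, the move is $(S,4\eps)$-central.

Let $\rho = t^{-1} \cdot \lambda$. Because $t$ commutes with itself, $\rho(t) = \lambda(t)$, and $\gamma(tx) = t$ if and only if $\sel_\rho(x) = t$. The estimate follows from Lemma \ref{lem.clocks}.
\end{proof}

\section{A local criterion for the Schmidt property}\label{sec.criterion}

The transformations of Lemma \ref{lem.move} almost commute with $\Gamma$, but there is no reason why they should almost fix any given set. The next proposition says that it suffices to achieve this for an approximate copy of the set.

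\begin{proposition}\label{prop.criterion}
Let $\cA$ be a nonempty class of pmp actions of $\Gamma$ that is stable under taking the product with the Bernoulli action on $[0,1]^\Gamma$. Assume that for every $X$ in $\cA$, every measurable map $f$ from $X$ to a finite set, every $S$ and every $\eps > 0$, there exist $X'$ in $\cA$, a measurable map $f'$ from $X'$ to the same finite set, and an $(S,\eps)$-central move $(\gamma,D)$ on $X'$ such that
\begin{itemize}
\item $\mu(D) \geq 1/10$;
\item $f'(Tx) = f'(x)$ for almost all $x \in D$;
\item the laws of $(f(sx))_{s \in S}$ and $(f'(sx))_{s \in S}$ are $\eps$-close in total variation.
\end{itemize}
Then $\Gamma$ has the Schmidt property.
\end{proposition}
\begin{proof}
Put $K = \{0,1\}^\N$ and let $\Gamma$ act on $K^\Gamma$ by $(g\om)_h = \om_{hg}$. Let $f_k(\om)$ consist of the first $k$ bits of $\om_e$. For $X$ in $\cA$ and a measurable map $F : X \to K$, the law of $(F(hx))_{h \in \Gamma}$ is an invariant measure on $K^\Gamma$. Let $\cC$ be the weak$^*$ closure of the set of these laws. It is compact and metrizable. The distributions of $(f_k(s\om))_{s \in S}$, for varying $k$ and $S$, determine its topology.

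Let $S_n$ be finite sets increasing to $\Gamma$. Define $\cC_n$ as the set of $\nu \in \cC$ for which there exists a move $(\gamma,D)$, with $\gamma$ continuous and $D$ clopen, that is $(S_n,2^{-n})$-central for $\nu$ and satisfies
$$\nu(D) > 1/11 \quad\text{and}\quad \nu(\{\om \in D \mid f_n(T\om) \neq f_n(\om)\}) < 2^{-n} \; .$$
These are strict inequalities between measures of clopen sets, so $\cC_n$ is open.

We claim that $\cC_n$ is dense. Take $(X,F)$ as above, $k \geq n$, $S \supset S_n$ and $\eps < 2^{-n}$. Apply the hypothesis to the map $f$ given by the first $k$ bits of $F$. Define $F' : X' \to K$ so that its first $k$ bits are $f'$ and finitely many further bits encode $\gamma$ and $1_D$. Decoding these bits gives a continuous map $\gamma_0$ and a clopen set in $K^\Gamma$. Intersect this set with the clopen set where $\gamma_0(\om) \neq e$ and $\gamma_0(\gamma_0(\om)\om) = \gamma_0(\om)$. We obtain a move on $K^\Gamma$ whose pullback to $X'$ is $(\gamma,D)$. So the law defined by $F'$ belongs to $\cC_n$, and the claim follows.

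For $g \neq e$, the set of $\nu \in \cC$ with $\nu(\{\om \mid g\om = \om\}) < 1/n$ is open, because the fixed point set is closed. It is also dense: keep the first $k$ bits of $F$ and replace the others by the binary digits of one coordinate of an independent Bernoulli action.

By Baire's theorem, some $\nu \in \bigcap_n \cC_n$ defines an essentially free action. Let $(\gamma_n,D_n)$ be the corresponding moves, with transformations $T_n$. All error terms are summable in $n$, so they tend to zero for almost every ergodic component of $\nu$. By Fatou's lemma, the measure of $D_n$ has a positive $\limsup$ for a non-negligible set of components. After passing to a subsequence, we find a free ergodic measure $\mu$ with the following properties.
\begin{itemize}
\item $\inf_n \mu(D_n) > 0$, and the sets $D_n$ and $D_n' = T_n(D_n)$ are asymptotically invariant.
\item For every $s \in \Gamma$, we have $T_n s \om = s T_n \om$ on $D_n$ outside a set whose measure tends to zero.
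\item For every measurable $B$, we have $\mu(\{\om \in D_n \mid 1_B(T_n \om) \neq 1_B(\om)\}) \to 0$.
\end{itemize}
To see the last property, note that it holds for sets defined by one of the $f_k$. By the second property it holds for their translates, hence for cylinder sets. It then holds for all $B$, because $T_n$ preserves the measure on $D_n$.

Put $B_n = D_n - D_n'$. If $\mu(B_n)$ is bounded below along a subsequence, consider the involutions that exchange the disjoint sets $B_n$ and $T_n(B_n)$ by means of $T_n$ and fix everything else. They form a nontrivial central sequence. If $\mu(B_n) \to 0$, use ergodicity to extend $T_n|_{D_n}$ to an element of the full group that is the identity outside $D_n \cup D_n'$. We again get a nontrivial central sequence.
\end{proof}

\section{Inner amenable ICC groups have the Schmidt property}\label{sec.icc}

We give two ways to satisfy the criterion, and then show that one of them is always available.

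\subsection{Making a Bernoulli action constant along cyclic subgroups}

\begin{proposition}\label{prop.cyclic}
The group $\Gamma$ has the Schmidt property in each of the following cases.
\begin{enumerate}
\item Some invariant mean on $\Gamma$ gives positive mass to the set of elements of infinite order.
\item There are a conjugation invariant set $L$ of elements of prime order and an atomless invariant mean $m$ on $L$ such that, for every $t \in L$, the centralizer of $t$ has mass $1$.
\end{enumerate}
\end{proposition}
\begin{proof}
In case 1, let $L$ be the set of elements of infinite order. For a $\Gamma$-set $I$, define the $\Gamma$-set
$$I^* = \{(t,O) \mid t \in L, \; O \text{ is an orbit of $\la t \ra$ in $I$}\} \; , \qquad g \cdot (t,O) = (gtg^{-1},gO) \; .$$
We say that $t$ \emph{separates} $J \subset I$ if distinct points of $J$ lie in distinct $\la t \ra$-orbits.

{\bf Claim.} There is a class $\cI$ of $\Gamma$-sets, containing $L$ and the left translation action on $\Gamma$, and stable under finite disjoint unions and under $I \mapsto I^*$, with the following property. For every $I \in \cI$, every finite $J \subset I$ and all $S,\eps$, there is an $(S,\eps)$-invariant measure on $L$ whose support consists of elements that separate $J$.

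In case 1, let $\cI$ be the class of all $\Gamma$-sets. If $t$ has infinite order, then $t^{k!}$ separates $J$ for all large $k$. Indeed, it fixes the points of $J$ with a finite $\la t\ra$-orbit, and its nontrivial powers move the other points out of $J$. So it suffices to push an $(S,\eps)$-invariant measure on $L$ forward under the equivariant map $t \mapsto t^{k!}$, for $k$ large.

In case 2, let $\cI$ consist of the $\Gamma$-sets $I$ such that $m(\{t \mid j \in \la t \ra i\}) = 0$ for all $i \neq j$ in $I$. The elements that separate a given finite set then have mass $1$, which yields the required measures. Clearly $L \in \cI$. The left translation action is in $\cI$, because a given $g \neq e$ lies in $\la t \ra$ for only finitely many $t$ of prime order.

Let $I \in \cI$ and take distinct points $(t_1,O_1)$ and $(t_2,O_2)$ of $I^*$. Fix $i \in O_1$. Suppose that $t$ commutes with $t_1$ and that a power of $t$ maps the first point to the second. Then $t_1 = t_2$, and $\la t \ra i$ meets the finite set $O_2$, which does not contain $i$. Such elements $t$ have mass $0$. So $I^* \in \cI$, and the claim is proved.

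We apply Proposition \ref{prop.criterion} to the class of actions $[0,1]^I$ with $I \in \cI$. Let $f,S,\eps$ be given. By approximation, we may assume that $f(x) = F((x_j)_{j \in J})$ for a finite set $J \subset I$. Take a small $\delta > 0$ and an $(S,\delta)$-invariant measure $\lambda$ on $L$ all of whose points separate $S^{-1}J$. Let $X'$ be the product of the clock space of $L$ and $[0,1]^{I^*}$. This action belongs to our class. The move $(\gamma,D)$ of Lemma \ref{lem.move} only depends on the clocks indexed by $L$. It is thus defined on $X'$, and $\mu(D) \geq 1/2$. Put
$$f'(u,y) = F\bigl( (y_{(t,\la t \ra j)})_{j \in J} \bigr) \quad\text{where}\;\; t = \gamma(u) \; .$$
If $u \in D$, then $\gamma(tu) = t$. Moreover, $t$ fixes all the indices $(t,\la t \ra j)$. So $f'(tu,ty) = f'(u,y)$, which means that $f' \circ T = f'$ on $D$.

Outside a set of measure $|S|\delta$, we have $\gamma(su) = sts^{-1}$ for all $s \in S$, and then
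$$f'(su,sy) = F\bigl( (y_{(t,\la t \ra s^{-1}j)})_{j \in J} \bigr) \; .$$
Given $u$, the variables $y_{(t,\la t\ra i)}$ with $i \in S^{-1}J$ are independent and uniform, because $t$ separates $S^{-1}J$. The right hand sides therefore have the same joint law as $(f(sx))_{s \in S}$. It remains to take $\delta$ small enough.
\end{proof}

\subsection{Copying an action along a move}

\begin{proposition}\label{prop.copy}
Suppose that for all $S$ and $\delta > 0$, there are $(S,\delta)$-invariant measures $\lambda,\rho$ on $\Gamma$ such that
\begin{equation}\label{eq.moving}
\sum_{t \in \Gamma} \lambda(t) \sum_{g \in \Gamma} \min\bigl(\rho(g),\rho(tgt^{-1})\bigr) < \delta \; .
\end{equation}
Then $\Gamma$ has the Schmidt property.
\end{proposition}
\begin{proof}
We apply Proposition \ref{prop.criterion} to the class of all pmp actions. Let $X,f,S,\eps$ be given, and take $\lambda,\rho$ for a small $\delta$. Let $X_0$ be the product of two clock spaces of $\Gamma$ and of the space $\{0,1\}^\Gamma$ of fair bits, with $\Gamma$ acting by conjugation on all indices. Use the first clock space to define the move $(\gamma,D)$ associated with $\lambda$ in Lemma \ref{lem.move}. Use the second one to define $\sel_\rho$, and let $c(u)$ be the bit of $u \in X_0$ with index $\sel_\rho(u)$.

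Note that $c(tu)$ is the bit of $u$ with index $\sel_{t^{-1}\rho}(u)$. So $\mu(c \circ s \neq c) < \delta$ for $s \in S$. Also, $\sel_\rho$ and $\sel_{t^{-1}\rho}$ agree with probability at most the inner sum in \eqref{eq.moving}. When they differ, the two bits are independent. Put
$$D_0 = \{u \in D \mid c(u) = 0, \; c(Tu) = 1\} \; .$$
The first clock space is independent of $c$ and its translates. So Lemma \ref{lem.move} gives $\mu(D_0) \geq (1-\delta)/8$. The move $(\gamma,D_0)$ is $(S,O(\delta))$-central, by the same argument as in that lemma, and $T(D_0)$ is disjoint from $D_0$.

Define $\eta : X_0 \to \Gamma$ by $\eta = \gamma$ on $T(D_0)$ and $\eta = e$ elsewhere. On $X' = X_0 \times X$, put
$$f'(u,x) = f(\eta(u)^{-1}x) \; .$$
For $u \in D_0$, we have $\eta(u) = e$ and $\eta(Tu) = \gamma(u)$. So $f'(Tu,\gamma(u)x) = f(x) = f'(u,x)$. Outside a set of measure $O(|S|\delta)$, we have $\eta(su) = s\eta(u)s^{-1}$ for all $s \in S$, and then $f'(su,sx) = f(s\,\eta(u)^{-1}x)$. Since $\eta(u)^{-1}x$ has the same law as $x$, the hypotheses of Proposition \ref{prop.criterion} hold when $\delta$ is small enough.
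\end{proof}

\subsection{Proof of Theorem \ref{thm.icc}}

Let $\fM$ be the weak$^*$ compact convex set of all conjugation invariant means on $\Gamma$. It is stable under the convolution $(m * m')(F) = \int \int F(tt') \, dm'(t') \, dm(t)$. Assume that $\Gamma$ is inner amenable and fix an atomless $m_0 \in \fM$.

Suppose first that $\Gamma$ has a torsion free subgroup $\Gamma_0$ of finite index. Let $\check m_0$ be the image of $m_0$ under inversion. The mean $\check m_0 * m_0$ is atomless. It gives $\Gamma_0$ the mass $\sum_{g\Gamma_0} m_0(g\Gamma_0)^2 > 0$. So case 1 of Proposition \ref{prop.cyclic} applies.

From now on, $\Gamma$ is ICC. By case 1 of Proposition \ref{prop.cyclic}, we may assume that every $m \in \fM$ is concentrated on the torsion elements. Call a subgroup $H \subset \Gamma$ \emph{big} if $m(H) = 1$ for all $m \in \fM$. Conjugates and finite intersections of big subgroups are big. The following are therefore normal subgroups of $\Gamma$:
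\begin{align*}
W &= \{g \in \Gamma \mid g \text{ has finitely many conjugates under some big subgroup}\} \; , \\
C &= \{g \in \Gamma \mid \text{the centralizer of $g$ is big}\} \; , \\
N &= \text{the intersection of all big subgroups} \; .
\end{align*}

{\bf Case 1: $W$ is not big.} Then $\Gamma - W$ carries an invariant mean, and hence an $(S,\delta)$-invariant measure $\rho$, for any given $S$ and $\delta$. Let $\pi$ be the conjugation representation on $\ell^2(\Gamma - W)$ and put $\xi = \sqrt{\rho}$. The contractions $P_m = \int \pi(t) \, dm(t)$ satisfy $P_m P_{m'} = P_{m*m'}$. So the weakly compact convex set $\{P_m \xi \mid m \in \fM\}$ is invariant under all of them. Its unique element $\xi_0$ of minimal norm is fixed by every $P_m$. This means that
$$\int \|\pi(t)\xi_0 - \xi_0\|^2 \, dm(t) = 0 \quad\text{for all}\;\; m \in \fM \; .$$
Suppose that $\xi_0 \neq 0$, and let $F$ be the finite set where $|\xi_0|$ is maximal. Every $t$ for which $\|\pi(t)\xi_0 - \xi_0\|$ is small enough normalizes $F$. So the normalizer of $F$ is big and $F \subset W$, which is absurd.

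We conclude that $P_m \xi = 0$ for some $m \in \fM$. Approximating $m$, we find an $(S,\delta)$-invariant measure $\lambda$ with $\sum_t \lambda(t) \la \pi(t)\xi,\xi \ra < \delta$. Since $\min(a,b) \leq \sqrt{ab}$, this implies \eqref{eq.moving}. So Proposition \ref{prop.copy} applies.

{\bf Case 2: $m_0(C) > 0$.} Let $L$ be the set of elements of prime order in $C$. Condition $m_0$ on the nontrivial torsion elements of $C$ and push it forward along $t \mapsto L \cap \la t \ra$. We get an invariant mean on $L$, which is atomless because $\Gamma$ is ICC. By the definition of $C$, case 2 of Proposition \ref{prop.cyclic} applies.

{\bf Case 3: $W$ is big and $m_0(C) = 0$.} For $g \in W - C$, put
$$K(g) = \bigl\{ c \neq e \;\big|\; m(\{t \mid gtg^{-1}t^{-1} = c\}) > 0 \;\text{ for some } m \in \fM \bigr\} \; .$$
Since $g \in W$, the commutator $gtg^{-1}t^{-1}$ takes finitely many values when $t$ runs through a suitable big subgroup. So $K(g)$ is finite. It is nonempty because $g \notin C$. If $H$ is any big subgroup and $m \in \fM$, the elements $t$ with $t \in H$ and $gtg^{-1} \in H$ have mass $1$. Hence $K(g) \subset H$. We conclude that $K(g) \subset N$. Pushing $m_0$ forward along the equivariant map $K$, we get an invariant mean $m_1$ on $N - \{e\}$. By our assumption, it is concentrated on torsion elements.

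Since $W$ is big, $N \subset W$. Since $N$ lies in every big subgroup, every element of $N$ then has a finite conjugacy class in $N$. By Dicman's lemma \cite[14.5.7]{Ro}, the normal closure $N_t$ in $N$ of a torsion element $t \in N$ is finite.

Let $L$ be the set of elements of prime order that belong to a finite minimal normal subgroup of $N$. It is invariant under conjugation by $\Gamma$. For a nontrivial torsion element $t \in N$, the set $L \cap N_t$ is finite and nonempty. So $m_1$ pushes forward to an invariant mean on $L$, which is atomless because $\Gamma$ is ICC. Distinct minimal normal subgroups of $N$ commute. Each element of $L$ therefore commutes with all but finitely many elements of $L$, and case 2 of Proposition \ref{prop.cyclic} applies. \qed

\section{Vanishing of $\ell^2$-Betti numbers}\label{sec.betti}

For a tracial von Neumann algebra $(M,\tau)$, denote by $\cU(M)$ the algebra of affiliated operators. The \emph{rank} of an element of $\cU(M)$ is the trace of its support. The rank is subadditive and does not increase under multiplication on either side. Write $\cU = \cU(\cL(\Gamma))$. Let $C_n = \C[\Gamma^{n+1}]$ be the homogeneous chain complex, on which $\Gamma$ acts by left translation.

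We use two known facts. First, $\beta_n^{(2)}(\Gamma)$ is the supremum of the dimensions of the finitely generated projective submodules of $H_n(\cU \otimes_{\C\Gamma} C_*)$, see \cite[Chapter 8]{Lu}. Second, the ring $\cU$ is self-injective \cite{Be}.

\begin{proof}[Proof of Theorem \ref{thm.betti}]
Suppose that $\beta_n^{(2)}(\Gamma) > 0$. A nonzero projective submodule of the homology has a nonzero homomorphism to $\cU$. By self-injectivity, it extends to a functional on $n$-chains that vanishes on boundaries. We thus find a cocycle $c : \Gamma^{n+1} \to \cU$ with $c(g\Delta) = u_g c(\Delta)$, and a cycle $\si = \sum_{j=1}^r a_j \otimes \Delta_j$, such that
$$w := \la c,\si \ra = \sum_j a_j \, c(\Delta_j) \neq 0 \; .$$
Multiply $\si$ on the left and $c$ on the right by projections of trace close to $1$. This makes all $a_j$ and $c_j := c(\Delta_j)$ bounded, while keeping $w \neq 0$. Multiplying $\si$ by $w^*$, we may also assume that $\tau(w) > 0$.

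Let $S$ consist of the inverses of the vertices of the simplices $\Delta_j$. Given $\eps > 0$, take an $(S,\eps)$-invariant measure $\lambda$ on $\Gamma$ with $\|\lambda\|_2 < \eps$. Let $X$ be the clock space of $\Gamma$. Put $\gamma = \sel_\lambda$ and $M = L^\infty(X) \rtimes \Gamma$. We extend scalars from $\cU$ to $\cU(M)$.

The maps $\vphi_x : \Gamma \to \Gamma$ given by $\vphi_x(g) = g \, \gamma(g^{-1}x)$ satisfy $\vphi_{hx}(hg) = h\vphi_x(g)$. We apply them to simplices vertex by vertex. By this equivariance, the finite sum
$$\Phi(a \otimes \Delta) = \sum_{\Delta'} a \, 1_{\{x \mid \vphi_x(\Delta) = \Delta'\}} \otimes \Delta'$$
gives a well defined chain map on $\cU(M) \otimes_{\C\Gamma} C_*$. In the same way, the prism operator
$$(g_0,\ldots,g_n) \mapsto \sum_{i=0}^n (-1)^i (g_0,\ldots,g_i,\vphi_x(g_i),\ldots,\vphi_x(g_n))$$
defines a homotopy between $\Phi$ and the identity. Hence
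$$w = \la c,\Phi(\si) \ra = \sum_j a_j b_j \quad\text{where}\quad b_j = \sum_{\Delta'} 1_{\{x \mid \vphi_x(\Delta_j) = \Delta'\}} \, c(\Delta') \; .$$

Let $B_j$ be the set of $x$ such that $\vphi_x(g) = \gamma(x) g$ for all vertices $g$ of $\Delta_j$. By Lemma \ref{lem.clocks}, $\mu(B_j) \geq 1 - (n+1)\eps$. Put $V = \sum_t 1_{\{\gamma = t\}} u_t \in M$. The equivariance of $c$ gives $1_{B_j} b_j = 1_{B_j} V c_j$. So the element
$$R = w - \sum_j a_j V c_j$$
has rank at most $r(n+1)\eps$. Since $\|V\|_2 = 1$, the norm $\|R\|_2$ is bounded independently of $\eps$. By the Cauchy--Schwarz inequality, $\tau(R) = O(\sqrt{\eps})$. On the other hand,
$$|\tau(a_j V c_j)| = \Bigl| \sum_t \lambda(t) \, \tau(u_t c_j a_j) \Bigr| \leq \eps \, \|c_j a_j\|_2 \; .$$
Letting $\eps \to 0$, we get the contradiction $\tau(w) = 0$.
\end{proof}

\section{An inner amenable group without the Schmidt property}\label{sec.example}

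The group will contain an infinite Heisenberg group $N$ over $\F_2$ that carries all invariant means. A relative property~(T) will force the elements of $N$ that occur in a central sequence to commute with each other asymptotically. One further generator, which only normalizes a subgroup of $N$, will make such commutation impossible.

\subsection{A tower of permutation modules}

Given finite sets $Z_1,Z_2,\ldots$ of odd cardinality, define inductively
$$Y_k = \bigoplus_{l<k} E_l \; , \qquad F_k = Y_k \times Z_k \; , \qquad E_k = \Bigl\{ f : F_k \to \F_2 \;\Big|\; \sum_{z \in Z_k} f(y,z) = 0 \;\text{ for all } y \Bigr\} \; ,$$
starting with $Y_1 = \{0\}$. We call the sets $\{y\} \times Z_k$ \emph{fibers}. Because $|Z_k|$ is odd, the form $\la f,f' \ra = \sum_t f(t)f'(t)$ is nondegenerate on $E_k$.

Put $E = \bigoplus_k E_k$ and $\widehat E = \prod_k E_k$. We view their elements as functions on $\bigsqcup_k F_k$. For a nonzero $a \in E$, let $\lev a$ be the largest $k$ with $a_k \neq 0$. For $t \in F_k$, let $y_t \in Y_k$ be its first coordinate. Let $e_t \in E_k$ be the indicator function of the fiber of $t$ with the point $t$ removed. Then $\la e_t,f \ra = f(t)$ for all $f \in E_k$.

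A \emph{tower map} is a family $h$ of permutations of the sets $F_k$ such that $y_{ht} = h y_t$ for all $t$. Here $h$ acts on functions by $(hf)(t) = f(h^{-1}t)$. Tower maps form a group. This group preserves every $E_k$ and its form, and $he_t = e_{ht}$. The group $\bA = \prod_k \Alt(Z_k)$ acts by tower maps through the inductive formula $g(y,z) = (gy,g_k z)$.

We call $f : F_k \to \F_2$ \emph{rich} if, for every nonzero $\alpha : Y_k \to \F_2$, the proportion of $z \in Z_k$ with $\sum_y \alpha(y) f(y,z) = 1$ lies in $[1/3,2/3]$.

\begin{lemma}\label{lem.detect}
Assume that $|Z_k| > 2^{|Y_k|}$. Let $f \in \widehat E$ be such that $f_k$ is rich, and let $a \in E$ have level $k$. Choose $g \in \bA$ according to the Haar measure. Conditionally on $g_1,\ldots,g_{k-1}$, the pairing $\la f,ga \ra$ takes each of its two values with probability at least $2/9$.
\end{lemma}
\begin{proof}
The terms of level less than $k$ only depend on $g_1,\ldots,g_{k-1}$. We may therefore assume that $a \in E_k - \{0\}$ and that $g \in \Alt(Z_k)$ only acts on the second coordinate. Write $a^z$ and $f^z$ for the columns $a(\cdot,z)$ and $f(\cdot,z)$. Then $\la f,ga \ra = \sum_z \la f^{gz},a^z \ra$.

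Two columns of $a$ coincide, so we may as well take $g$ uniform in $\Sym(Z_k)$. The columns are not all equal, because their number is odd, their sum is zero and $a \neq 0$. Take $z_1,z_2$ with $\alpha := a^{z_1} + a^{z_2} \neq 0$. Replacing $g$ by $g \circ (z_1\,z_2)$ changes $\la f,ga \ra$ by $\la f^{gz_1} + f^{gz_2},\alpha \ra$. By richness, this equals $1$ with probability at least $2 \cdot \frac13 \cdot \frac23$. The event in question is invariant under the replacement, so both values are equally likely on it.
\end{proof}

By \cite{CK}, there is a group $G$ with property~(T) that surjects onto $\Alt(n)$ for infinitely many $n$. Let $G_1,G_2$ be two copies of $G$. Put $H = G_1 * G_2 * \la \si \ra$, where $\si$ has infinite order.

\begin{lemma}\label{lem.tower}
There exist sets $Z_k$, an action of $H$ by tower maps, subsets $Z_k^\circ \subset Z_k$ and permutations $\kappa$ of the sets $F_k^\circ = Y_k \times Z_k^\circ$ with the following properties. We call the points of $F_k - F_k^\circ$ \emph{holes} and write $F^\circ = \bigsqcup_k F_k^\circ$.
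\begin{enumerate}
\item We have $|Z_k| > 2^{|Y_k|}$ and $2 \leq |Z_k - Z_k^\circ| \leq |Z_k|/(10k)$.
\item For every $K$, each element of $\bA$ agrees on $F_1,\ldots,F_K$ with an element of $G_1 G_2 G_1$.
\item There are $\theta \in \widehat E$, rich functions $\vphi_k \in E_k$ and elements $h_K \in G_1$ such that
$$(\si + 1)(h_K + 1)\theta = (\vphi_1,\ldots,\vphi_K,0,0,\ldots) \quad\text{for all}\;\; K \; .$$
\item We have $y_{\kappa t}(\kappa t') = y_t(t')$ for all $t,t' \in F^\circ$.
\item Suppose that $w \in Y_k$ takes different values at two holes of one fiber. Then every $f : F_k \to \F_2$ with $f(t) = \la w,y_{\kappa t} \ra$ for all $t \in F_k^\circ$ is rich.
\end{enumerate}
\end{lemma}
\begin{proof}
We proceed by induction. Suppose that everything has been defined on the levels below $k$, including $h_1,\ldots,h_{k-1}$. Choose a quotient $\Alt(n_k)$ of $G$, with $n_k$ very large in terms of $k$, $n_{k-1}$ and $|Y_k|$.

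{\it The groups $G_1$ and $G_2$.} Let $Z_k$ have odd cardinality $n_k$ or $n_k + 1$. Write it as the union of two subsets $Z_k^1,Z_k^2$ of cardinality $n_k$. Let $G_i$ act on $Z_k$ through a surjection onto $\Alt(Z_k^i)$, and on $F_k$ by $g(y,z) = (gy,gz)$. The simple groups $\Alt(n_l)$ are pairwise non-isomorphic, so $G_i$ surjects onto $\prod_{l \leq k} \Alt(Z_l^i)$. By double transitivity, $\Alt(Z_l) = \Alt(Z_l^1)\Alt(Z_l^2)\Alt(Z_l^1)$. This gives 2.

{\it The element $\si$.} Let $\theta_k$ be the indicator function of a subset of $Z_k^1$ whose cardinality is even and within $2$ of $n_k/2$. We view functions on $Z_k$ as functions on $F_k$, so that $\theta_k \in E_k$. The functions $\theta_k,h_1\theta_k,\ldots,h_{k-1}\theta_k$ cut $Z_k^1$ into at most $2^k$ cells. Since $n_k$ is large, we can choose disjoint \emph{blocks} such that
\begin{itemize}
\item each block lies in one cell and is identified with $\F_2^{Y_k} \times \F_2$;
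\item the blocks cover at least $9/10$ of $Z_k$;
\item equally many blocks lie in $\{\theta_k = 0\}$ and in $\{\theta_k = 1\}$.
\end{itemize}
Define $u : Z_k \to \F_2$ by $u(c,i) = i$ on the blocks and $u = 0$ elsewhere. The functions $\theta_k$ and $\theta_k + u$ have supports of equal size, both contained in $Z_k^1$. So there is $h_k \in G_1$ that acts on $Z_1,\ldots,Z_{k-1}$ as $h_{k-1}$ does and satisfies $h_k \theta_k = \theta_k + u$.

For $y \in Y_k$, define the involution $\rho_y$ of $Z_k$ by $\rho_y(c,i) = (c,i + c_y)$ on each block and as the identity elsewhere. Define $\si$ on $F_k$ by $\si^{-1}(y,z) = (\si^{-1}y,\rho_y z)$. For $K < k$, the function $(h_K + 1)\theta_k$ is constant on every block, so it is annihilated by $\si + 1$. For $K \geq k$, we will have $(h_K + 1)\theta_k = u$. The function $\vphi_k := (\si+1)u$ takes the value $c_y$ at $(y,(c,i))$, and vanishes outside the blocks. So it is rich. This gives 3.

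{\it The permutation $\kappa$.} Every fiber of level less than $k$ contains a hole. So the restriction map $r$ from $Y_k$ to the functions on $\bigsqcup_{l<k} F_l^\circ$ is surjective. Let $D$ be its kernel. Choose $Z_k^\circ$ satisfying 1, with cardinality divisible by $|D|^{|Y_k|}$. Choose a map $z \mapsto (d(y,z))_{y \in Y_k}$ from $Z_k^\circ$ to $D^{Y_k}$ that takes every value equally often. For each $y \in Y_k$, choose $s(y) \in Y_k$ with $r(s(y)) = r(y) \circ \kappa^{-1}$.

The map $(y,z) \mapsto s(y) + d(y,z)$ from $F_k^\circ$ to $Y_k$ takes every value exactly $|Z_k^\circ|$ times. Indeed, a given value can only come from the $|D|$ elements $y$ of one coset of $D$, and each of them contributes $|Z_k^\circ|/|D|$ points. So there is a permutation $\kappa$ of $F_k^\circ$ with
$$y_{\kappa(y,z)} = s(y) + d(y,z) \; .$$
Property 4 holds by construction when $t'$ has lower level than $t$. Otherwise both sides are zero.

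Finally, if $w$ is as in 5, then $w$ is not orthogonal to $D$. For $z$ uniform in $Z_k^\circ$, the bits $\la w,d(y,z) \ra$, $y \in Y_k$, are therefore independent and fair. Since $Z_k^\circ$ fills at least $9/10$ of $Z_k$, property 5 follows.
\end{proof}

\subsection{Construction of the group}

Fix a free ultrafilter on $\N$. Extend the form to $\widehat E$ by taking the limit of $\sum_{k \leq n} \la a_k,b_k \ra \in \F_2$ along this ultrafilter. The extension is bilinear and $H$-invariant. Let $\widehat N = \widehat E \times \widehat E \times \F_2$, with the product
$$(a,b,c)(a',b',c') = (a+a',\, b+b',\, c+c'+\la a,b' \ra) \; .$$
The element $\zeta = (0,0,1)$ is central, and the commutator of the two elements above is $\zeta^{\la a,b' \ra + \la a',b \ra}$. The subgroup $N = E \times E \times \F_2$ is normal. We write $a(v)$ for the first coordinate of $v \in N$. The group $H$ acts diagonally on $\widehat N$. Define $\Lambda \subset \widehat N \rtimes H$ as the subgroup generated by $H$, $(\theta,0,0)$ and $(0,\theta,0)$. It is finitely generated.

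\begin{lemma}\label{lem.rigid}
The group $\Lambda$ contains $N$. If $\xi_n$ is a sequence of almost invariant unit vectors in a unitary representation $\pi$ of $\Lambda$, then the distance from $\xi_n$ to the subspace of $N$-invariant vectors tends to zero.
\end{lemma}
\begin{proof}
Put $\vphi^K = (\vphi_1,\ldots,\vphi_K,0,\ldots)$. By 2 and 3 of Lemma \ref{lem.tower}, each element $(g\vphi^K,0,0)$ with $g \in \bA$ is a product of a bounded number of elements of $G_1 \cup G_2 \cup \{\si^{\pm 1},(\theta,0,0)\}$. The bound does not depend on $g$ or $K$. By Lemma \ref{lem.detect}, every nonzero $a \in Y_{K+1}$ satisfies $\la g\vphi^K,a \ra = 1$ with probability at least $2/9$, for a random $g \in \bA$.

In particular, the vectors $g\vphi^K$ span $Y_{K+1}$, so that $E \times 0 \times 0 \subset \Lambda$. Let $Q_K$ be the projection onto the vectors that are invariant under $Y_{K+1} \times 0 \times 0$. Decomposing $\xi_n$ according to the characters of this finite group, we get
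$$\frac{8}{9} \, \|\xi_n - Q_K \xi_n\|^2 \leq \int_{\bA} \|\pi(g\vphi^K,0,0)\xi_n - \xi_n\|^2 \, dg \; .$$
Because $G_1$ and $G_2$ have property~(T), the right hand side tends to zero uniformly in $K$. So $\xi_n$ is almost invariant uniformly on $E \times 0 \times 0$. The same arguments apply to $0 \times E \times 0$. Every element of $N$ is a product of at most six elements of these two subgroups. Hence $N \subset \Lambda$ and $\sup_{v \in N} \|\pi(v)\xi_n - \xi_n\| \to 0$, which proves the lemma.
\end{proof}

For $t \in F_k$, put $\ell(t) = (e_t,y_t,0) \in N$. Since $e_t$ and $y_t$ are supported on different levels, $\ell(t)^2 = e$. We have
$$[\ell(t),\ell(t')] = \zeta^{y_t(t') + y_{t'}(t)} \quad\text{and}\quad h\ell(t)h^{-1} = \ell(ht) \quad\text{for}\;\; h \in H \; .$$
Let $P \subset N$ be generated by $\zeta$ and the elements $\ell(t)$ with $t \in F^\circ$. The vectors $e_t$, $t \in F^\circ$, are linearly independent, because every function on $F_k^\circ$ extends to an element of $E_k$. So $v \mapsto a(v)$ is injective on $P/\la \zeta \ra$. It also follows that $P$ is presented by the commutator relations above, together with the requirements that the generators are involutions and that $\zeta$ is central. By 4 of Lemma \ref{lem.tower}, the formulas $\zeta \mapsto \zeta$ and $\ell(t) \mapsto \ell(\kappa t)$ define an automorphism of $P$. We set
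$$\Gamma = \Lambda *_P (P \rtimes \Z) \; ,$$
where the generator of $\Z$, again denoted by $\kappa$, acts by this automorphism. The group $\Gamma$ is generated by $\Lambda$ and $\kappa$, so it is finitely generated.

\begin{lemma}\label{lem.group}
\begin{enumerate}
\item $\Gamma$ is inner amenable, and every invariant mean on $\Gamma$ is concentrated on $P$.
\item Every $v \in P - \la \zeta \ra$ has an $H$-conjugate $\om$ such that $a(\om)$ takes different values at two holes of one fiber.
\item The FC-center of $\Gamma$ is $\la \zeta \ra$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. The finite sets $\ell(F_k)\la \zeta \ra$ are pairwise disjoint and invariant under conjugation by $\Lambda$. Conjugation by $\kappa$ preserves the subset $\ell(F_k^\circ)\la \zeta \ra$, whose relative size tends to $1$. So $\Gamma$ is inner amenable.

The second statement is a standard ping-pong argument, see \cite{Ef,DTW}. Let $B$ be the set of elements of $\Gamma - P$ whose reduced form starts with a letter of $\Lambda - P$. The sets $\kappa^i B \kappa^{-i}$, $i \geq 1$, are disjoint. So $B$ has mass zero for every invariant mean. Finally, $\Gamma - P \subset B \cup g^{-1}Bg$ for any $g \in \Lambda - P$.

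2. Let $k$ be the level of $a(v) \neq 0$. Then $a(v)$ is nonconstant on some fiber of $F_k$. An element of $\Alt(Z_k)$ moves two points of that fiber with different values to two holes. Now apply 2 of Lemma \ref{lem.tower}.

3. The element $\zeta$ is central. By 1, every finite conjugacy class lies in $P$. For $v \in P$, the function $a(v)$ is constant on the holes of each fiber. We conclude by 2.
\end{proof}

\subsection{Proof of Theorem \ref{thm.example}}

Let $\Gamma \actson (X,\mu)$ be free and ergodic. Suppose that $T_n x = \gamma_n(x) x$ is a nontrivial central sequence. Consider the unitary representation
$$(\pi(g)\xi)(x)(h) = \xi(g^{-1}x)(g^{-1}hg) \quad\text{on}\quad L^2(X;\ell^2(\Gamma)) \; .$$
By freeness, the unit vectors $\xi_n(x) = \delta_{\gamma_n(x)}$ are almost invariant. We record three consequences.
\begin{itemize}
\item We have $\mu(\{x \mid \gamma_n(gx) = g\gamma_n(x)g^{-1}\}) \to 1$ for all $g \in \Gamma$. By property~(T), the convergence is uniform in $g \in G_1G_2G_1$.
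\item By Lemma \ref{lem.group}, $\mu(\gamma_n \in P) \to 1$.
\item We have $\mu(\gamma_n = g) \to 0$ for every $g \neq e$. Indeed, $T_n$ asymptotically fixes every set, and $X$ is covered by countably many sets $B$ with $gB \cap B = \emptyset$.
\end{itemize}
So the sets $A_n = \{x \mid \gamma_n(x) \in P - \la \zeta \ra\}$ are asymptotically invariant, and there is $c > 0$ with $\mu(A_n) \geq c$ for large $n$.

{\bf Step 1.} \emph{There are $\om \in N$ and $B \subset X$ with $\mu(B) > 0$ such that $a(\om)$ takes different values at two holes of one fiber and}
\begin{equation}\label{eq.commute}
\mu(\{x \in B \mid \gamma_n(x) \text{ does not commute with } \om\}) \to 0 \; .
\end{equation}
By Lemma \ref{lem.rigid}, there are $n_0$ and an $N$-invariant vector $\xi$ such that $\|\xi(x) - \xi_{n_0}(x)\| < 1/2$ on a non-negligible subset of $A_{n_0}$. So for some $\om \in P - \la \zeta \ra$, the set
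$$B = \{x \mid |\xi(x)(\om)| > 1/2 > |\xi(x)(\om\zeta)|\}$$
has positive measure. Let $x \in B$ and suppose that $\gamma_n(x)$ belongs to $N$ and does not commute with $\om$. By the $N$-invariance of $\xi$,
$$\xi(T_n x)(\om) = \xi(x)\bigl(\gamma_n(x)^{-1}\om\gamma_n(x)\bigr) = \xi(x)(\om\zeta) \; .$$
So $T_n x \notin B$. Since $\mu(T_nB \mathbin{\triangle} B) \to 0$, we obtain \eqref{eq.commute}. For every $h \in H$, the pair $(h\om h^{-1},hB)$ satisfies \eqref{eq.commute} as well. By Lemma \ref{lem.group}, we can therefore arrange the condition on $a(\om)$.

{\bf Step 2.} \emph{There are $k_0$ and $f \in \widehat E$ such that $f_k$ is rich for all $k > k_0$ and}
\begin{equation}\label{eq.orth}
\mu\bigl(\{x \in \kappa^{-1}B \mid \gamma_n(x) \in P \text{ and } \la f,a(\gamma_n(x)) \ra = 0\}\bigr) \to \mu(B) \; .
\end{equation}
Choose $f \in \widehat E$ such that $[\ell(\kappa t),\om] = \zeta^{f(t)}$ for all $t \in F^\circ$. Then
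$$[\kappa v \kappa^{-1},\om] = \zeta^{\la f,a(v) \ra} \quad\text{for all}\;\; v \in P \; ,$$
because both sides are homomorphisms that agree on the generators. Since $\gamma_n(\kappa x) = \kappa\gamma_n(x)\kappa^{-1}$ with probability tending to $1$, formula \eqref{eq.orth} follows from \eqref{eq.commute}. Take $k_0$ such that the first two coordinates of $\om$ lie in $Y_{k_0+1}$. For $k > k_0$ and $t \in F_k^\circ$, we have $f(t) = \la a(\om),y_{\kappa t} \ra$. So $f_k$ is rich, by 5 of Lemma \ref{lem.tower}.

{\bf Step 3.} \emph{The contradiction.} Put $\delta = \mu(B)/10$ and take $r$ with $(1-2c/9)^r < \mu(B)/2$. We choose large integers $n_1,\ldots,n_r$ one after the other. Write $v_i = \gamma_{n_i}(x)$ and $J(x) = \{i \mid x \in A_{n_i}\}$. Let $\Theta$ be the set of $r$-tuples of elements of $N$ whose first coordinates are all orthogonal to $f$. We can ensure the following.
\begin{enumerate}
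\item[(a)] The tuple $(v_i)$ lies in $\Theta$ with probability at least $\mu(B) - \delta$. This follows from \eqref{eq.orth}.
\item[(b)] For every $h \in G_1G_2G_1$, the probabilities that $(v_i) \in \Theta$ and that $(hv_ih^{-1}) \in \Theta$ differ by at most $\delta$. This follows from the uniform equivariance recorded above.
\item[(c)] For some $K$, outside a set of measure $\delta$, the numbers $\lev a(v_i)$ with $i \in J(x)$ are strictly increasing in $i$ and lie in the interval $(k_0,K]$. This is possible because only finitely many elements of $P$ have a first coordinate of given level.
\item[(d)] We have $\int (7/9)^{|J(x)|} \, d\mu(x) \leq (1-2c/9)^r + \delta$. Indeed, by ergodicity, asymptotically invariant sets are asymptotically independent of any given set.
\end{enumerate}
By 2 of Lemma \ref{lem.tower}, there is a random element $h \in G_1G_2G_1$, independent of $x$, that acts on $F_1,\ldots,F_K$ as a uniformly distributed element $(g_k)$ of $\prod_{k \leq K}\Alt(Z_k)$.

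Fix $x$ outside the exceptional set of (c). For $i \in J(x)$, the pairing $\la f,h\,a(v_i) \ra$ only depends on the $g_k$ with $k \leq \lev a(v_i)$. By Lemma \ref{lem.detect}, it vanishes with probability at most $7/9$, conditionally on the $g_k$ with $k < \lev a(v_i)$. Since the levels are distinct, all these pairings vanish with probability at most $(7/9)^{|J(x)|}$. Combining this with (a), (b) and (d), we get
$$\mu(B) - 2\delta \;\leq\; \Prob\bigl((hv_ih^{-1})_i \in \Theta\bigr) \;\leq\; (1-2c/9)^r + 2\delta \;<\; \mu(B)/2 + 2\delta \; .$$
This contradicts the choice of $\delta$. So no free ergodic action of $\Gamma$ has a nontrivial central sequence. Together with Lemma \ref{lem.group}, this proves the theorem. \qed

\end{document}
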